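\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\prf}{\noindent{\bf Proof.}\ }
\newcommand{\prfe}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\cal X}}
\newcommand{\Y}{{\cal Y}}
\newcommand{\T}{{\cal T}}
\newcommand{\K}{{\cal K}}
\newcommand{\Rem}{{\cal R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Op}{\operatorname{Op}}

\title{Needle crystals in the Stefan problem\\ with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the planar two-phase Stefan problem with weakly anisotropic surface tension has steadily growing needle crystals at every undercooling between $0$ and $1$, and that their speeds obey the $7/4$ power law of microscopic solvability theory. For isotropic surface tension we show that no slow needle crystal close to Ivantsov's parabola exists.
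\end{abstract}

\section{Introduction}
The Stefan problem describes a solid and its melt which exchange latent heat across a moving interface. In an undercooled melt flat fronts are unstable~\cite{MS}, and the solid grows in dendrites whose tips advance at a constant, reproducible speed. This paper is concerned with the way surface tension selects that speed.

Let a curve $\Gamma(t)$ divide the $(x,y)$-plane into a solid $\Omega^-(t)$ and a liquid $\Omega^+(t)$. Let $\nu=(\cos\theta,\sin\theta)$ be the normal pointing into the liquid, $V$ the normal velocity and $\kappa$ the curvature, positive for a convex solid. The temperature $v$ satisfies
\begin{align}
&\partial_tv-\Delta v=0&&\text{in }\Omega^\pm(t),\label{heat}\\
&v=-(1-\alpha\cos4\theta)\kappa&&\text{on }\Gamma(t),\\
&V=-[\partial_\nu v]^+_-&&\text{on }\Gamma(t),\label{stefan}\\
&v\to-S&&\text{as }x\to+\infty.\label{far}
\end{align}
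Here $S\in(0,1)$ is the undercooling and $\alpha\ge0$ is the strength of the fourfold anisotropy. For $\alpha=0$, and up to sign conventions, (\ref{heat})--(\ref{stefan}) is the system whose flat steady states were shown to be stable by Had\v{z}i\'c and Guo~\cite{HG}.

A {\em needle crystal} is a classical solution with bounded temperature which translates in the $x$-direction with a speed $c>0$, and whose interface is the graph of an even function of $y$ tending to $-\infty$. We pass to the moving frame, measure lengths in units of $2/c$, and set $T=v+S$ and $\sigma=c/2$. The problem becomes
\begin{align}
&LT:=\Delta T+2\partial_xT=0\ \text{ off }\Gamma,\qquad T\to0\ \text{ as }x\to+\infty,\label{tw1}\\
&[\partial_\nu T]^+_-=-2\cos\theta\ \text{ on }\Gamma,\label{tw2}\\
&T=S-\sigma(1-\alpha\cos4\theta)\kappa\ \text{ on }\Gamma.\label{tw3}
\end{align}
In the parabolic coordinates $z=x+iy=\frac P2(\rho+i\tau)^2$ we have
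\begin{equation}\label{parab}
2P|z|\,L=\partial_\rho^2+2P\rho\,\partial_\rho+\partial_\tau^2-2P\tau\,\partial_\tau .
\end{equation}
For $\sigma=0$ this gives Ivantsov's solution~\cite{Iv}. Its interface $\Gamma_0=\{\rho=1\}$ is the parabola $x=(P^2-y^2)/(2P)$, its temperature is $T_0=2Pe^P\int_{\max(\rho,1)}^\infty e^{-Ps^2}ds$, and the P\'eclet number $P$ is the unique root of
\[
S=\sqrt{\pi P}\,e^P\operatorname{erfc}\sqrt P .
\]
Without surface tension, therefore, every speed $c$ is possible.

\medskip\noindent{\em Notation.}
Let $Z_0(s)$ be the arclength parametrization of $\Gamma_0$ with $Z_0(0)=P/2$ and increasing ordinate $y_0(s)$, and let $\nu_0=e^{i\theta_0}$ be the normal. The function $\cos\theta_0=y_0'$ is comparable to $(1+|y_0|)^{-1}$. For a function $n(s)$ let $\Gamma_n$ be the curve $Z=Z_0+n\nu_0$. We use the norms
\[
\|g\|_{\X^m}=\|g/\cos\theta_0\|_{C^m(\R)},\qquad \|n\|_{\Y^m}=\|n\|_\infty+\|n'\|_{\X^{m-1}},
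\]
where $C^m$ is a H\"older space if $m$ is not an integer. The spaces $\X^m$ and $\Y^m$ consist of the real even functions with finite norm. We write $h=\sqrt\sigma$, and $A\approx B$ if $A/B$ is bounded above and below. All constants may depend on $S$. Finally,
\[
J=\sqrt2\int_0^1\frac{x^{7/4}}{\sqrt{1-x^2}}\,dx .
\]

We can now state the main theorem.

\begin{theorem}\label{main}
There are a set ${\cal Z}\subset(0,\infty)$ without accumulation points in $[0,\infty)$, and numbers $a_1<a_2<\dots$ in ${\cal Z}$ with $a_j^{7/8}=j\pi/J+O(1)$, such that the following holds for every $S\in(0,1)$.
\begin{enumerate}
\item[\rm(a)] For each $j$ and every sufficiently small $\alpha>0$, problem (\ref{heat})--(\ref{far}) has a needle crystal with speed
\[
c=\big(2^{9/4}a_j^{-7/4}+o(1)\big)P^2\alpha^{7/4}\qquad(\alpha\to0).
\]
Its rescaled interface is a real analytic curve $\Gamma_n$ with $\|n\|_{\Y^8}=O(c)$.
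\item[\rm(b)] There is $\delta_*>0$ with the following property. Take any sequence of needle crystals with $c\to0$ and $\alpha=O(c^{4/7})$, whose rescaled interfaces $\Gamma_n$ satisfy
\begin{equation}\label{near}
n(0)=0,\qquad\|n\|_{\Y^8}\le\delta_* .
\end{equation}
Then every limit point of $2^{9/7}\alpha(P^2/c)^{4/7}$ lies in ${\cal Z}$.
\item[\rm(c)] If $\alpha=0$, no needle crystal of sufficiently small speed satisfies (\ref{near}).
\end{enumerate}
\end{theorem}

The condition $n(0)=0$ only fixes the position of the tip. By (b), slow needle crystals satisfying (\ref{near}) have $c\le C\alpha^{7/4}$, and by (a) this order is attained.

The proof goes through a modified problem which can be solved for every small speed. Fix $b>0$ so small that the function
\begin{equation}\label{phi}
\phi(s)=\frac{s^{10}}{(b+|s|)^{14}}\qquad\text{satisfies}\qquad\int_0^\infty\phi(s)\cos s\,ds>0 .
\end{equation}
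We replace (\ref{tw3}) by
\begin{equation}\label{tw3m}
T=S-\sigma(1-\alpha\cos4\theta)\kappa+\lambda\,\phi(y/h)\quad\text{on }\Gamma,
\end{equation}
where the number $\lambda$ is an additional unknown.

\begin{theorem}\label{modified}
For small $\sigma>0$ and $0\le\alpha\le\sqrt\sigma$, the problem (\ref{tw1}), (\ref{tw2}), (\ref{tw3m}) has a solution $(\Gamma_n,\lambda)$ which depends continuously on $(\sigma,\alpha)$ and satisfies
\[
\|n\|_{\Y^8}\le C\sigma,\qquad|\lambda|\le C\sigma^2 .
\]
\end{theorem}

For the evolution problem with surface tension, global weak solutions were constructed in~\cite{Lu} and local smooth solutions in~\cite{EPS}. Stability of planes and spheres is treated in~\cite{HG} and~\cite{Ha}, and radial solutions with jumps in~\cite{NS}.

The integral equation for steady dendrites goes back to Nash and Glicksman~\cite{NG}. Computations~\cite{Me} and formal asymptotics~\cite{BP,BHL} led in the 1980s to the theory of {\em microscopic solvability}. It predicts that isotropic surface tension destroys the Ivantsov family, and that anisotropy restores a discrete set of solutions with $c\sim P^2\alpha^{7/4}$. See the surveys~\cite{KKL,BM}; the second covers arbitrary P\'eclet numbers. The effect is smaller than every power of $\sigma$. The method of detecting it in the complex plane is due to Kruskal and Segur~\cite{KS}.

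The rigorous results known to us concern simplified models. Amick and McLeod~\cite{AM} proved nonexistence for a local model, which is an ordinary differential equation. Xie and Tanveer~\cite{XT} treated the related selection of Hele-Shaw fingers. The closest work is that of Xie~\cite{Xi} on the one-phase model in the limit of zero P\'eclet number, where the temperature is harmonic and conformal maps apply. He proved nonexistence for $\alpha=0$ and reduced existence for small $\alpha>0$ to the vanishing of a Stokes constant, whose zeros had been found numerically. Theorem~\ref{main} treats the full two-phase problem at every P\'eclet number and uses no numerical input. It does not address dynamical stability, waves far from the parabola, or three dimensions.

The proof has three parts. We first solve the modified problem on the real curve. The linearized operator is elliptic except at the tip and at frequency $1/h$, and this resonance is the reason for $\lambda$. Relaxing the problem at the tip is a device from~\cite{VB}. Next we continue the integral equation to complex $y$. The logarithm in the kernel produces a Volterra term, and all other nonlocal terms are holomorphic coefficients; this replaces the conformal map. We find that the sign of $\lambda$ is determined by the equation
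\begin{equation}\label{inner}
\Big(F-\frac a5F^5\Big)''=\xi-F^{-2},\qquad a=2^{9/7}\alpha\,(P^2/c)^{4/7},
\end{equation}
a form of the inner equation of the formal theory~\cite{BP,BM}. Finally we prove that this sign is nonzero at $a=0$ and changes infinitely often as $a\to\infty$.

Section~\ref{s:id} derives the integral equation in its real and complex forms. Section~\ref{s:lin} solves the linearized problem. Equation (\ref{inner}) is studied in Section~\ref{s:inner}, and Section~\ref{s:complex} relates it to $\lambda$. The two theorems are proved in Section~\ref{s:main}.

\section{Integral identities}\label{s:id}
Put $r=|z|$ and $G(z)=\pi^{-1}e^{-x}K_0(r)$, so that $LG=-2\delta_0$. The function $e^rK_0(r)$ is a symbol of order $-1/2$ at infinity, and $\nabla(r+x)=(r+x,y)/r$. Hence, away from the origin and with $E=e^{-(r+x)/2}$,
\begin{equation}\label{kernel}
G\le Cr^{-1/2}E,\qquad|\partial^\beta G|\le C_\beta(1+|y|)r^{-3/2}E\quad(\beta\ne0).
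\end{equation}
Let $n$ be small in $\Y^2$. Then $\im Z'\approx\cos\theta_0$, so $\Gamma_n$ is a graph over the $y$-axis. The potential $T(z)=\int_{\Gamma_n}G(z-z')\,dy'$ is bounded and satisfies (\ref{tw1}) and (\ref{tw2}). It is the only such function, because tempered solutions of $Lu=0$ in the plane are polynomials. Condition (\ref{tw3m}) therefore reads
\begin{equation}\label{ie}
\T(n)+\sigma\K(n)=S+\lambda\,\phi(\im Z/h),
\end{equation}
where $\K(n)$ is the value of $(1-\alpha\cos4\theta)\kappa$ at $Z(s)$ and
\[
\T(n)(s)=\int_\R G\big(Z(s)-Z(s')\big)\im Z'(s')\,ds' .
\]

Write $y=y_0(s)$ and $y'=y_0(s')$, and evaluate $r$ and $E$ at $Z(s)-Z(s')$. We claim that
\begin{equation}\label{farint}
\int_{|s-s'|\ge1}(1+|y-y'|)\,r^{-3/2}E\,dy'\le C\cos\theta_0(s).
\end{equation}
Indeed $|(n\nu_0)(s)-(n\nu_0)(s')|\le C\|n\|_{\Y^1}\min(1,|y-y'|)$, so $r\approx|y-y'|(1+|y+y'|)$. It suffices to consider large $y>0$. For $-y/2\le y'\le2y$ we have $r\approx y|y-y'|$ and $|y-y'|\ge1/(Cy)$, which gives a contribution $O(1/y)$. For $-2y\le y'\le-y/2$ we have $E\le e^{-y^2/(Cr)}$, so the integrand is $O(y^{-2})$. For $|y'|\ge2y$ we have $E\le Ce^{-y'^2/C}$. This proves (\ref{farint}).

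\begin{lemma}\label{expand}
Let $m>1$ be a non-integer. Then $\T(n)=S+An+N(n)$, where
\begin{equation}\label{A}
An=-n\cos\theta_0-{\rm p.v.}\int\partial_xG\big(Z_0(s)-Z_0(s')\big)n(s')\,ds',
\end{equation}
and the following statements hold.
\begin{enumerate}
\item[\rm(a)] $N(0)=0$, and for $n,\tilde n$ small in $\Y^{m+1}$,
\[
\|N(n)-N(\tilde n)\|_{\X^m}\le C\big(\|n\|_{\Y^{m+1}}+\|\tilde n\|_{\Y^{m+1}}\big)\|n-\tilde n\|_{\Y^{m+1}}.
\]
\item[\rm(b)] Up to an operator bounded from $\X^{m-1}$ to $\X^m$, $A$ is a pseudodifferential operator with symbol $-e^{-i\theta_0(s)\sgn k}$ for $|k|\ge1$.
\item[\rm(c)] $An$ is the boundary value from the solid of $2\partial_xW$, where
\[
W(z)=-\frac12\int G\big(z-Z_0(s')\big)n(s')\,ds',\qquad LW=n\,\delta_{\Gamma_0}.
\]
\end{enumerate}
\end{lemma}
\prf
Differentiate $\T$ at $n=0$ and integrate by parts in the term containing $(n\sin\theta_0)'$. Since $-\nu_0\cos\theta_0+Z_0'\sin\theta_0=-1$, the terms containing $n(s')$ give the integral in (\ref{A}). The remaining term is $n(s)$ times the mean of the two normal derivatives of $T_0$, which are $0$ and $-2\cos\theta_0$. This proves (\ref{A}), and (c) is the jump relation for single layers.

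Split the integrals by a cutoff in $s-s'$ which equals $1$ on $[-1,1]$. In the near part of $\T$ put $s'=s+\tau$. Then $Z(s)-Z(s')=\tau q$ with $q=-\int_0^1Z'(s+\vartheta\tau)\,d\vartheta$ and $|q|\approx1$, and $G(\tau q)=G_1(\tau,q)\log|\tau|+G_2(\tau,q)$ with smooth $G_1,G_2$. As $C^m$ is an algebra and $\im Z'\in\X^m$, the near part is a smooth map from a ball of $\Y^{m+1}$ to $\X^m$.

In the second variation of the far part, every term contains a derivative of $G$, bounded factors depending on $s$, and a measure bounded by $C\,dy'$. The same is true after up to $\lceil m\rceil$ differentiations in $s$. So (\ref{kernel}) and (\ref{farint}) bound the second variation in $\X^m$, and (a) follows.

By (\ref{farint}) again, the far part of $A$ maps $\X^0$ into every $\X^m$. On the diagonal, $\partial_xG$ equals $\sin\theta_0/(\pi(s-s'))$ up to a smooth function and a smooth multiple of $\log|s-s'|$, with bounds uniform in $s$. This gives (b).
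\prfe

We now write (\ref{ie}) in a form which makes sense for complex $y$. Suppose that $(n,\lambda)$ solves (\ref{ie}) and that, for some constant $K$,
\begin{equation}\label{hyp}
\|n\|_{\Y^5}\le K\sigma,\qquad|\lambda|\le K\sigma^2,\qquad0\le\alpha\le K\sigma^{4/7}.
\end{equation}
Write $\Gamma_n$ as $x=\zeta(y)$ and set
\[
\omega=\frac{iy}P,\qquad\zeta=P\Big(\frac{1+\omega^2}2+\eta(\omega)\Big),\qquad p=\omega+\eta'(\omega)=i\tan\theta .
\]
Then $(1-\alpha\cos4\theta)\kappa=P^{-1}\frac d{d\omega}U(p)$, where
\[
U(p)=\int_0^p\Big(1-\alpha-\frac{8\alpha q^2}{(1-q^2)^2}\Big)\frac{dq}{(1-q^2)^{3/2}} .
\]
For complex $(\omega,\eta)$ put $z=\zeta+P\omega$ and $w=\zeta-P\omega$; on the real curve $w=\bar z$. Call $(\omega,\eta)$ {\em admissible} if $z$ lies in the liquid and $w$ in the solid. For the parabola, $z=\frac P2(1+\omega)^2$ and $w=\frac P2(1-\omega)^2$, and these lie in the correct phases when $0<\re\omega\le1$. Fix a large rectangle ${\cal Q}=[0,1]+i[0,C]$. We continue $\phi$ from the positive axis as the rational function $\phi_+(s)=s^{10}(b+s)^{-14}$.

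\begin{lemma}\label{complexform}
For imaginary $\omega\in{\cal Q}$,
\begin{equation}\label{ce}
\frac\sigma{P^2}\frac d{d\omega}U(p)=H(\omega,\eta)+\int_0^\omega H_1\big(\omega,\omega',\eta(\omega)-\eta(\omega')\big)d\omega'+\frac\lambda P\,\phi_+\Big(\frac{P\omega}{ih}\Big).
\end{equation}
Here $H_1$ is entire and independent of $\sigma$. In a fixed neighbourhood of ${\cal Q}\times\{0\}$, the function $H$ is holomorphic at admissible points and continuous up to the real curve. Both functions commute with complex conjugation. Moreover $H-H_0$ and its derivatives of order at most $2$ are $O(\sigma)$, where $H_0$ is holomorphic near ${\cal Q}\times\{0\}$, is independent of $\sigma$, and satisfies
\begin{equation}\label{H0}
H_0(\omega,e)+\int_0^\omega H_1(\omega,\omega',e)\,d\omega'=\frac e{1+\omega}+O(e^2).
\end{equation}
\end{lemma}
\prf
For $z'\in\Gamma_n$ put $z_1=z-z'$ and $w_1=w-\bar z'$. Then
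\[
G=\pi^{-1}e^{-(z_1+w_1)/2}K_0(\sqrt{z_1w_1})=-\frac I{2\pi}\log(z_1w_1)+\text{an entire function},
\]
where $I=e^{-(z_1+w_1)/2}I_0(\sqrt{z_1w_1})$ is entire. If $y_1$ is large, the part $|y'|>y_1$ of the potential is holomorphic for $(z,w)$ in the bounded set of interest, with a Gaussian bound on its integrand.

At admissible points neither $z_1$ nor $-w_1$ lies on the negative axis, because $\Gamma_n$ is a symmetric graph. So their principal logarithms are defined. On the real curve, for $y>0$,
\[
\log(z_1w_1)=\log z_1+\log(-w_1)+i\pi\sgn y'-2\pi i\,{\bf 1}_{\{0<y'<y\}}.
\]
Therefore $T=M(z,w)+i\int_0^yI\,dy'$ on $\Gamma_n$, where
\[
M=-\frac1{2\pi}\int_{-y_1}^{y_1}I\,\big\{\log z_1+\log(-w_1)+i\pi\sgn y'\big\}dy'+\text{a holomorphic function}.
\]
This is (\ref{ce}) with $H=(S-M)/P$ and $H_1=-I$. The substitution $y'\to-y'$ shows that $M(\bar z,\bar w)=\overline{M(z,w)}$.

Let $M_0$ and $H_0$ be the corresponding functions for the parabola. Write the two logarithmic terms as contour integrals in $z'$ and in $\bar z'$. For the parabola their densities are analytic, so the contours can be deformed and $M_0$ extends across $\Gamma_0$. Moving the contours to $\Gamma_n$, we see that $M-M_0$ consists of a holomorphic function of size $O(\sigma)$ and of logarithmic integrals over $\Gamma_n$ whose densities are $O(\sigma)$ in $C^3$. The bound on $H-H_0$ follows from the Plemelj--Privalov theorem.

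By analyticity it suffices to check (\ref{H0}) for imaginary $\omega$. The value at $e=0$ vanishes because $T_0=S$ on $\Gamma_0$. The derivative in $e$ is $-(\partial_z+\partial_w)(M_0+i\int_0^yI\,dy')$. Compare this with the boundary value of $-\partial_xT_0$ from the solid, which is zero. The only difference is that the Cauchy integral with kernel $1/z_1$ is now evaluated from the liquid. So the derivative equals
\[
-[\partial_zT_0]^+_-=e^{-i\theta_0}\cos\theta_0=(1+\omega)^{-1}.
\]
\prfe

\section{The linearized problem and the basic estimates}\label{s:lin}
We begin with zero surface tension.

\begin{lemma}\label{zst}
Let $m>2$ be a non-integer. For $g\in\X^m$ there is exactly one $n=Bg\in\Y^m$ with $An=g$ and $n(0)=0$, and $\|Bg\|_{\Y^m}\le C\|g\|_{\X^m}$.
\end{lemma}
\prf
{\bf Existence.} Let $\|g\|_{\X^m}=1$. We construct the function $W$ of Lemma~\ref{expand}(c). In the solid, $G(z-P)$ is a positive solution of $Lu=0$ comparable to $(1+|z|)^{-1/2}$. Using it as a barrier, we obtain a solution $u$, even in $y$, with $u=g$ on $\Gamma_0$. By Schauder estimates its $C^m$ norm on unit discs is $O((1+|z|)^{-1/2})$. Define
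\[
2W^-(x,y)=\int_0^xu(x',0)\,dx'-\int_0^y(y-y')(u_x+2u)(x,y')\,dy' .
\]
Then $2W^-_x=u$ and $LW^-=0$. Moreover $W^-=O((1+|z|)^{1/2})$, $W^-_y=O(1)$, and $\nabla^2W^-=O((1+|z|)^{-1/2})$ in $C^{m-1}$. Consequently $\partial_\nu W^-\in\Y^m$, and in the coordinates (\ref{parab}) the boundary function
\[
\partial_\tau W^-=P\,(W^-_y-W^-_x\tan\theta_0)
\]
is bounded in $C^m$ as a function of $s$.

In the liquid, let $u_1$ be a solution of $2P|z|Lu_1=2Pu_1$, odd in $\tau$, with these boundary values. It exists and is $O(e^{-P\rho^2/2})$, since $e^{-P\rho^2/2}$ is a supersolution. Schauder estimates give the same bound in $C^m$ on unit discs of the $z$-plane. Put
\[
W^+=f(\rho)+\int_0^\tau u_1\,d\tau',\qquad f''+2P\rho f'=-\partial_\tau u_1(\rho,0),
\]
where $f(1)$ and $f'(1)$ are chosen so that $W^+$ and $W^-$ agree to first order at the tip. Then $f$ is bounded, $W^+=W^-$ on $\Gamma_0$, and $LW^+=0$ by (\ref{parab}).

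For $1\le\rho\le2$ both $W^+$ and
\[
W^+_{\rho\rho}+2P\rho W^+_\rho=2P\tau u_1-\partial_\tau u_1
\]
are $O(1+|\tau|)$, hence so is $W^+_\rho$. Thus $\partial_\nu W^+=P^{-1}W^+_\rho\cos\theta_0$ is bounded. Since $\partial_sW^+_\rho=\partial_\nu u_1$ on $\Gamma_0$, it belongs to $\Y^m$.

Set $n=[\partial_\nu W]^+_-$. Then $n(0)=0$ and $LW=n\delta_{\Gamma_0}$. Both $W$ and the single layer of Lemma~\ref{expand}(c) are $O((1+|z|)^{1/2})$, so they differ by a constant. Hence $An=g$.

{\bf Uniqueness.} Let $An=0$, and let $W$ be the single layer. In the solid, $W_x$ has zero boundary values and grows sublinearly. Comparison with small multiples of the supersolution $P-x$ gives $W_x=0$. So $W$ is affine and even in $y$, hence constant, in the solid. In the liquid, comparison with small multiples of $1+\int G(z-Z_0(s'))(1+|s'|)\,ds'$ shows that $W$ is a multiple of $T_0$. Therefore $n$ is a multiple of $\cos\theta_0$, and $n(0)=0$ gives $n=0$.
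\prfe

Put $\phi_h(s)=\phi(y_0(s)/h)$. Then $\|\phi_h\|_{\X^j}\le Ch^{-j}$ for $j\le10$, and $\|\phi_h/\cos\theta_0\|_{L^1}\le Ch$.

\begin{lemma}\label{resolvent}
Let $m=15/2$. For small $h$ there is a linear map $g\mapsto(n,\lambda)$ from $\X^m$ to $\Y^{m+2}\times\R$, depending continuously on $h$, such that
\[
An-h^2n''=g+\lambda\phi_h,
\]
\[
\|n\|_{\Y^{m+j}}\le Ch^{-j-1/2}\|g\|_{\X^m}\quad(j=0,1,2),\qquad|\lambda|\le Ch^{m-1/2}\|g\|_{\X^m}.
\]
\end{lemma}
\prf
We use the calculus of the symbol classes $S^\mu=S^\mu_{1,0}$ and their boundedness on H\"older--Zygmund spaces~\cite[Chapter 2]{Ta}. Conjugation by $\cos\theta_0$ preserves these classes. The principal part of ${\cal L}=A-h^2\partial_s^2$ has the symbol
\[
l(s,k)=h^2k^2-e^{-i\theta_0\sgn k}.
\]
For $k>0$ it factors as $(hk+q)(hk-q)$ with $q=e^{-i\theta_0/2}$.

Let $D=-i\partial_s$. Choose an even $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Choose real $\chi,\tilde\chi\in C_c^\infty(0,\infty)$ with $\chi=1$ on $[1/2,2]$ and $\tilde\chi\chi=\chi$. Let $\Lambda$ be a large constant and
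\[
\chi_e(k)=1-\psi(k/\Lambda)-\chi(h|k|).
\]
Let $\|g\|_{\X^m}=1$ and $\tilde g=g+\lambda\phi_h$. We treat the three terms of
\[
\tilde g=2\re\chi(hD)\tilde g+\chi_e(D)\tilde g+\psi(D/\Lambda)\tilde g
\]
separately.

{\bf Resonant frequencies.} Let $f=\chi(hD)\tilde g$ and $e(s)=\exp(-\frac ih\int_0^sq)$. The function
\[
w(s)=-\frac i{h\,e(s)}\int_s^{\pm\infty}ef\,ds'\qquad(\pm s\ge0)
\]
solves $(hD-q)w=f$ on $\R$ provided that
\[
{\cal I}(\tilde g):=\int_\R e\,\chi(hD)\tilde g\,ds=0 .
\]
This number is real, because $s\to-s$ conjugates both factors. Since $|e|=\exp(-\frac1h\int_0^s\sin\frac{\theta_0}2)$, in the formula for $w$ we have
\[
|e(s')/e(s)|\le\exp\big(-\min(|s-s'|,|s-s'|^2)/(Ch)\big).
\]
Also $\|\chi(hD)g\|_{\X^0}\le Ch^m$, so $|{\cal I}(g)|\le Ch^{m+1/2}$. Rescaling $s$ by $h$ gives ${\cal I}(\phi_h)/h\to\int_\R\phi(s)\cos s\,ds>0$. We take $\lambda=-{\cal I}(g)/{\cal I}(\phi_h)$, so that $|\lambda|\le Ch^{m-1/2}$. Using the supremum bound for $g$ and the $L^1$ bound for $\phi_h$, we get $\|w\|_{\X^0}\le Ch^{m-1/2}$. Put
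\[
n_1=2\re\Op\Big(\frac{\tilde\chi(hk)}{hk+q}\Big)w .
\]
This symbol is $O(h^{-\mu})$ in $S^{-\mu}$ for every $\mu$. Hence $\|n_1\|_{\X^{m+j}}\le Ch^{-j-1/2}$ for $-1\le j\le2$. The composition formula and Lemma~\ref{expand}(b) give
\[
\|{\cal L}n_1-2\re f\|_{\X^m}\le Ch^{1-m}\|w\|_{\X^0}\le Ch^{1/2}.
\]

{\bf Elliptic frequencies.} The symbol $(1+h^2k^2)\chi_e/l$ is bounded in $S^0$, uniformly in $h$ and $\Lambda$. So $n_2=\Op(\chi_e/l)\tilde g$ obeys the bounds of the lemma. Since $\chi_e$ vanishes for $|k|\le\Lambda$,
\[
\|{\cal L}n_2-\chi_e(D)\tilde g\|_{\X^m}\le C\|(1-\psi(2D/\Lambda))\tilde g\|_{\X^{m-1}}\le C(\Lambda^{-1}+h^{1/2}).
\]

{\bf Low frequencies.} Let $n_3=B\psi(D/\Lambda)\tilde g$. Then $\|n_3\|_{\Y^{m+2}}\le C_\Lambda$, and the error $h^2n_3''$ is at most $C_\Lambda h^2$ in $\X^m$.

The functions $n_1,n_2,n_3$ are real and even. Choosing first $\Lambda$ large and then $h$ small, we obtain ${\cal L}(n_1+n_2+n_3)=g+\lambda\phi_h+{\cal E}g$, where ${\cal E}$ has norm at most $1/2$ on $\X^m$. It remains to replace $g$ by $(1+{\cal E})^{-1}g$. Every operator used is norm continuous in $h>0$.
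\prfe

\section{The inner equation}\label{s:inner}
In this section $x$ and $t$ are complex variables. We consider equations
\begin{equation}\label{gen}
\epsilon^2\big(\Pi(f)\big)''=x-f^{-2}
\end{equation}
with a polynomial $\Pi$. Set $f_0=x^{-1/2}$ and
\[
Q=\frac{2x^{3/2}}{\Pi'(f_0)},\quad t=\frac1\epsilon\int^x\!\sqrt Q,\quad v=Q^{1/4}\big(\Pi(f)-\Pi(f_0)\big),\quad W=Q^{1/4}f_0\Pi'(f_0).
\]
We only use regions in which $|x\sqrt Q|\approx\epsilon|t|$ and all ratios $f_0^{j-1}\Pi^{(j)}(f_0)/\Pi'(f_0)$ are bounded. There $f/f_0=1+r+O(r^2)$ with $r=v/W$, and $W_t/W=O(1/|t|)$. Equation (\ref{gen}) becomes
\begin{equation}\label{liou}
v_{tt}-v=W\,{\cal G}(t,v/W),\qquad{\cal G}(t,0)=O(|t|^{-2}),\quad\partial_r{\cal G}=O(|t|^{-2}+|r|).
\end{equation}
Call a solution {\em slow} if $f/f_0=1+O(|t|^{-2})$. The difference $D=v-\tilde v$ of two slow solutions satisfies $D_{tt}=(1+O(|t|^{-2}))D$. Call a polygonal path {\em $\delta$-progressive} if its direction always makes an angle at most $\frac\pi2-\delta$ with the positive real axis.

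\begin{lemma}\label{ode}
Let $\delta>0$, and let $R$ be large, depending on $\delta$ and the constants above.
\begin{enumerate}
\item[\rm(a)] Let ${\cal D}\subset\{|t|\ge R\}$ be convex. Suppose there are points $t_\pm$, possibly at infinity in fixed directions, such that for every $t\in{\cal D}$ the path $t_-,t,t_+$ lies in ${\cal D}$ and is $\delta$-progressive. Then there is a slow solution on ${\cal D}$ with $|v|+|v_t|\le C|W||t|^{-2}$.
\item[\rm(b)] Two solutions coincide if they are slow along an asymptotically vertical half-line on which $\re t$ and $W$ are bounded.
\item[\rm(c)] Let $D_{tt}=(1+\gamma)D+g$ on a $\delta$-progressive path from $t_1$ to $t_2$, and let $\beta=\int|\gamma||dt|$ be small. Then on this path
\[
|e^tD(t)-e^{t_1}D(t_1)|\le C\Big(\beta|e^{t_1}D(t_1)|+|e^{2t-t_2}|\,(|D|+|D_t|)(t_2)+|e^t|\sup|g|\Big).
\]
\end{enumerate}
\end{lemma}
\prf
For (a), solve
\[
v(t)=-\frac12\int_{t_-}^te^{t'-t}W{\cal G}\,dt'-\frac12\int_t^{t_+}e^{t-t'}W{\cal G}\,dt' .
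\]
The exponentials are at most $e^{-|t-t'|\sin\delta}$, and $Wt^{-2}$ changes by a factor at most $e^{C|t-t'|/R}$. So the right side is a contraction on a ball for the norm $\sup|t^2v/W|$.

On the paths in (c), the homogeneous equation has solutions $D_\pm=e^{\pm t}(1+O(\beta))$ with $\partial_tD_\pm=\pm e^{\pm t}(1+O(\beta))$; see~\cite[Chapter 6]{Ol}. In (b) the same holds with errors $o(1)$ at infinity. No nontrivial combination of $D_\pm$ then tends to zero, which proves (b).

In (c), variation of constants gives a particular solution bounded, with its derivative, by $C\sup|g|$. Write the rest of $D$ as $c_-D_-+c_+D_+$. The Wronskian with $D_-$ at $t_2$ bounds $c_+$, and evaluation at $t_1$ determines $c_-$. The estimate follows.
\prfe

\begin{lemma}\label{diverge}
Let $\epsilon=1$, let $\Pi(f)=f$ or $\Pi(f)=-f^5/5$, and let $t=\int_0^x\sqrt Q$. There is no slow solution on a set $\{\re t\ge0,\ |t|\ge R\}$.
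\end{lemma}
\prf
Write $\Pi(f)=\pm f^m/m$ and $X=\pm x^{-(m+6)/2}$, a constant multiple of $t^{-2}$. The function $g=f/f_0$ satisfies
\begin{equation}\label{series}
g=\Big(1-X\,\Theta(\Theta+1)\frac{g^m}m\Big)^{-1/2},\qquad\Theta=\frac m2+\frac{m+6}2X\partial_X .
\end{equation}
This equation is invariant under $t\mapsto-t$. By Lemma~\ref{ode}(b), $g(-t)=g(t)$ on the imaginary axis. So $g$ is a bounded holomorphic function of $X$ near $0$, with a convergent expansion $g=1+\sum g_jX^j$. But (\ref{series}) gives inductively $g_j>0$ and $g_{j+1}\ge j^2g_j/2$, a contradiction.
\prfe

Equation (\ref{inner}) is of the form (\ref{gen}), with $t=\frac{4\sqrt2}7\xi^{7/4}+o(1)$ at infinity and $|W|\approx|t|^{-1/14}$. By Lemma~\ref{ode}, for each $a\ge0$ it has a unique slow solution $F_a$ on a half-plane $\re(e^{i\pi/4}t)\ge R$. Locally $R$ can be chosen independent of $a$, and $F_a$ depends analytically on $a$.

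On the real axis, $\im\Pi(F_a)$ tends to zero at infinity, and its second derivative is a positive multiple of itself. So $\im F_a$ either vanishes identically or has a fixed sign. This holds on any real half-line on which $\Pi'(f_0)>0$ and $F_a/f_0-1$ is small enough. We define
\[
\Sigma(a)=\sgn\im F_a(\xi)\quad(\xi\text{ large}),\qquad{\cal Z}=\{a\ge0:\Sigma(a)=0\}.
\]

\begin{prop}\label{stokes}
We have $0\notin{\cal Z}$, and ${\cal Z}$ has no finite accumulation point. There is a constant $\vartheta$ such that $\Sigma(a)=(-1)^j$ whenever $Ja^{7/8}=j\pi+\vartheta$ and $j$ is a large integer.
\end{prop}
\prf
If $F_0$ were real, reflection would contradict Lemma~\ref{diverge}. Locally $\Sigma$ is the sign of a real analytic function of $a$, so the second statement follows from the first. We prove the third in four steps.

{\bf Step 1. Geometry.}
The substitution $\xi=a^{1/2}x$, $F=a^{-1/4}f$ gives (\ref{gen}) with $\Pi(f)=f-f^5/5$ and $\epsilon=a^{-7/8}$. We take
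\[
\epsilon t=\Psi(x)=\sqrt2\int_0^x\frac{x'^{7/4}}{\sqrt{x'^2-1}}\,dx',
\]
where all roots, including $Q^{1/4}$, are positive for $x>1$ and are continued through the lower half-plane. In the variable $x^2$ this is a Schwarz--Christoffel map. It sends the quadrant $-\frac\pi2\le\arg x\le0$ conformally onto
\[
\{-7\pi/8\le\arg\Psi\le\pi/2,\ \im\Psi\le J\}.
\]
The segment $[0,1]$ goes to $[0,iJ]$, and $[1,\infty)$ goes to $iJ+[0,\infty)$. The map extends across $(0,1)$ by reflection. Outside a neighbourhood of $x=1$, (\ref{liou}) holds uniformly in $\epsilon$. We multiply $v$ and $W$ by $\epsilon^{13/22}$, so that $W$ converges to a nonzero multiple of $t^{-13/22}$ as $\epsilon\to0$.

Lemma~\ref{ode}(a) gives two slow solutions. The first, $v_1$, is defined on
\[
\{\re(e^{i\delta}t)\ge R,\ \im t\le J/\epsilon\}.
\]
Here $t_-$ lies at infinity down the slanted edge and $t_+=+\infty$; the small number $\delta$ is chosen in Step 2. By Lemma~\ref{ode}(b), $v_1$ corresponds to $F_a$. The second, $v_2$, is defined on the triangle with vertices $iR_0$ and $t_\pm=\frac{3J}{4\epsilon}(i\pm\delta_0)$, where $\delta_0$ is small and $R_0$ is large, both fixed.

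{\bf Step 2. A real approximate solution.}
Let $\Psi(x_1)=iJ/2$. On a fixed complex neighbourhood of $[x_1,2]$ we iterate
\[
f_{j+1}=\big(x-\epsilon^2(\Pi(f_j))''\big)^{-1/2},
\]
starting from $f_0$; this device is due to Neishtadt~\cite{Ne}. We have $f_1-f_0=O(\epsilon^2)$. At each later step we shrink the neighbourhood by $C_1\epsilon$. If $C_1$ is large, Cauchy's estimate shows that $\sup|f_{j+1}-f_j|$ is at least halved at each step. After a small multiple of $1/\epsilon$ steps we obtain, on a fixed neighbourhood, a function $f_*=f_0+O(\epsilon^2)$. It is real on the real axis and solves (\ref{gen}) up to an error $O(e^{-c_1/\epsilon})$, with $c_1>0$. Let $v_*$ be the corresponding function $v$.

Apply Lemma~\ref{ode}(c) to $v_2-v_*$ at the midpoints of horizontal segments whose length is a small multiple of $1/\epsilon$. We obtain $c_2\in(0,c_1)$, independent of $\delta$, such that
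\begin{equation}\label{v2}
|v_2-v_*|\le e^{-c_2/\epsilon}\qquad\text{for }|\epsilon t-iJ/2|\le c_2 .
\end{equation}
We now fix $\delta$ much smaller than $c_2$ and $\delta_0$. Let $t_2$ and $t_3$ be the points of the ray $\arg t=\frac\pi2-2\delta$ with imaginary parts $J/(2\epsilon)$ and $J/\epsilon$.

{\bf Step 3. The amplitude is not zero.}
Let $\epsilon\to0$ with $t$ bounded. After the scaling $x\to\epsilon^{4/11}x$, $f\to\epsilon^{-2/11}f$, the functions $v_1$ and $v_2$ converge to slow solutions for $\Pi(f)=-f^5/5$. The convergence follows from Montel's theorem and Lemma~\ref{ode}(b). The domains of the two limits together cover $\{\re t\ge0\}$ for large $|t|$. By Lemma~\ref{diverge}, their difference $D_\infty$ does not vanish identically on the ray. Lemma~\ref{ode}(c) then shows that $e^tD_\infty(t)$ converges along the ray to a number $C_*\ne0$.

Now apply Lemma~\ref{ode}(c) to $v_1-v_2$ on the path which follows the ray from a fixed point $t_1$ to $t_2$, and then runs horizontally for a length $c_2/\epsilon$. Here $\beta\le C/|t_1|$. Letting first $\epsilon\to0$ and then $t_1\to\infty$, and using (\ref{v2}), we get
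\[
e^{t_2}(v_1-v_*)(t_2)\to C_* .
\]

{\bf Step 4. Transport to the real axis.}
Apply Lemma~\ref{ode}(c) to $v_1-v_*$ on the path which follows the ray from $t_2$ to $t_3$, and then runs horizontally for a length $c_2/\epsilon$. This path lies in the domain of $f_*$ and at a fixed distance from $x=1$. So $\beta=O(\epsilon)$, and the other two error terms at $t_3$ are exponentially small. Hence $e^{t_3}(v_1-v_*)(t_3)\to C_*$.

The point $t_3$ corresponds to a real $x>1$, where $v_*$ is real and $Q^{1/4}$ is positive. Therefore
\[
\Sigma(a)=\sgn\im v_1(t_3)=\sgn\big(\im(C_*e^{-iJ/\epsilon})+o(1)\big).
\]
Since $1/\epsilon=a^{7/8}$, the proposition follows.
\prfe

\section{Estimates in the complex plane}\label{s:complex}
Throughout this section $(n,\lambda)$ solves (\ref{ie}) and satisfies (\ref{hyp}).

The curve $\Gamma_n$ is real analytic away from its tip, and also at the tip if $\lambda=0$. To see this, flatten it locally by a harmonic extension $\tilde\zeta$ of $\zeta$. Then $T^+$, $T^-$ and $\tilde\zeta$ solve a nonlinear elliptic boundary problem with analytic coefficients. Give $\tilde\zeta$ a weight one higher than $T^\pm$. The principal part then splits into the transmission problem for $T^\pm$ and the Laplace equation for $\tilde\zeta$ with $\tilde\zeta_{yy}$ prescribed on the boundary. Both satisfy the complementing condition, so Morrey's theorem~\cite[Section 6.7]{Mo} applies.

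For $0\le\re\omega\le1$ and $\im\omega\ge0$ set
\[
\Phi(\omega)=\int_\omega^1(1-q)^{3/4}(1+q)^{1/4}dq,\qquad t=\frac{P\Phi(\omega)}h,\qquad d=|1-\omega| .
\]
In this half-strip $-\frac{3\pi}8\le\arg(-\Phi')\le\frac12\arg(1-\omega)\le0$. So the level line of $\re\Phi$ through a point of $(0,1]$ moves up and to the left, and it meets the imaginary axis transversally at a point $i\tau_0$, $\tau_0>0$. We orient it from $i\tau_0$ to the real axis. These lines lie in ${\cal Q}$. Along them $t$ moves vertically, $|t|$ decreases, and $|t|\approx d^{7/4}/h$. Near the origin
\[
\re\Phi=\Phi(0)-\re\omega-\tfrac14(\im\omega)^2+\dots,
\]
and $\re\Phi$ is even in $\im\omega$. Consequently each line has length $O(\tau_0)$, and
\begin{equation}\label{geom}
\re\omega\ge\tau_0l/C\quad\text{at arclength $l$ from }i\tau_0 .
\end{equation}

Define $\Rem$ by writing the derivative of (\ref{ce}) as
\begin{equation}\label{de}
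\frac\sigma{P^2}\frac{d^2}{d\omega^2}U(p)=\frac{\eta'}{1+\omega}+\Rem .
\end{equation}

\begin{lemma}\label{continue}
Let $R$ be large, depending on $K$, and let $\sigma$ be small. Then $\eta$ continues holomorphically along every level line with $\re t\ge R$, as a solution of (\ref{ce}), and
\[
|\eta'|\le Cd\,|t|^{-2},\qquad|\eta''|\le C|t|^{-1},\qquad|\eta|+|\Rem|\le C\sigma d^{-3/2},
\]
with $C$ independent of $R$.
\end{lemma}
\prf
The function $\eta$ is holomorphic near $i\tau_0$. Points just to the right of $i\tau_0$ are admissible, and (\ref{ce}) holds there by uniqueness from boundary values. As long as $(\omega,\eta)$ is admissible and $U'(p)$ is finite and nonzero, (\ref{ce}) is a regular holomorphic Volterra equation, and Picard iteration continues $\eta$. We argue by continuity along the line, assuming
\begin{equation}\label{boot}
|\eta'|\le d\,|t|^{-3/2},\qquad|\eta''|\le|t|^{-1/2}.
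\end{equation}
This holds at $i\tau_0$, where $\eta,\eta',\eta''=O(\sigma)$, and it implies that $\eta=o(1)$. By (\ref{hyp}) we also have $\alpha d^{-2}\le C|t|^{-8/7}$, so $|U'(p)|\approx d^{-3/2}$.

Let $\mu=\sigma+\int|\eta'||d\omega|$, with the integral taken along the line up to the current point. We take the path in (\ref{ce}) along the imaginary axis and then along the line. Lemma~\ref{complexform} gives
\begin{equation}\label{Rest}
|\eta|+|\Rem|\le C\mu,\qquad|\Rem'|\le C(\mu+|\eta'|).
\end{equation}
Here we used that $\re(P\omega/ih)\ge0$, so the first two derivatives of the last term of (\ref{ce}) are $O(|\lambda|h^{-2})=O(\sigma)$.

Put $v=(-\Phi')^{1/2}\big(U(p)-U(\omega)\big)$, so that $|\eta'|\approx d^{9/8}|v|$. Since $\Phi'^2=(1-\omega^2)^{3/2}/(1+\omega)$, equation (\ref{de}) becomes
\[
v_{tt}=(1+\gamma)v+g,\qquad g=(-\Phi')^{-3/2}\Big(\Rem-\frac\sigma{P^2}U''(\omega)\Big),
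\]
where
\[
|\gamma|\le C\big(|t|^{-2}+\alpha d^{-2}+|\eta'|/d\big)\le C|t|^{-8/7}.
\]
On the line $|e^{\pm(t-t')}|=1$ and $\int|\gamma||dt|\le C$. We use variation of constants, integrate by parts once in the term containing $g$, and apply Gronwall's inequality. With (\ref{Rest}) this gives
\[
|v|+|v_t|\le C\Big(\sigma+\sup|g|+\int|g'||d\omega|\Big)\le C\big(\sigma d^{-29/8}+\mu d^{-9/8}\big).
\]
Hence $|\eta'|\le C(\sigma d^{-5/2}+\mu)$. A second application of Gronwall's inequality yields
\[
\mu\le C\sigma d^{-3/2},\qquad|v|+|v_t|\le C\sigma d^{-29/8}.
\]
These are the stated bounds for $\eta$, $\Rem$ and $\eta'$. Differentiating the definition of $v$ gives the bound for $\eta''$. For large $R$ they improve (\ref{boot}).

It remains to check admissibility. Where $\re\omega$ is bounded below it follows from $\eta=o(1)$. For small $\re\omega$ we have $\eta''=O(h)$. Consider $\re z-\zeta(\im z)$ along the line. For the parabola it is at least $\tau_0l/C$, by (\ref{geom}). For $\Gamma_n$ it still vanishes on the imaginary $\omega$-axis. So its derivative at $l=0$ changes by a factor $1+O(\sigma)$, and its second derivative changes by $O(h)$. Since $l\le C\tau_0$, it stays positive. The same argument applies to $w$.
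\prfe

The continuations along neighbouring lines agree. Thus $\eta$ is holomorphic in the region they sweep out, and it is $C^1$ up to the vertex $\omega=0$, where $\eta$ is real and $\eta'=0$. Let $\omega_R\in(0,1)$ be the point where $t=R$. By Cauchy's theorem, (\ref{ce}) holds on $[0,\omega_R]$ with a real path of integration.

\begin{lemma}\label{sign}
For large $R$ and small $\sigma$, $\sgn\im\eta'(\omega_R)=\sgn\lambda$.
\end{lemma}
\prf
Let $j=\im\eta$ on $[0,\omega_R]$. By Lemmas~\ref{complexform} and~\ref{continue}, the imaginary part of (\ref{ce}) is
\begin{equation}\label{imag}
\frac\sigma{P^2}(b_1j')'=b_2j+\int_0^\omega b_3(\omega,\omega')j(\omega')\,d\omega'+\frac\lambda P\im\phi_+\Big(\frac{P\omega}{ih}\Big),
\end{equation}
with $j(0)=j'(0)=0$. Here $b_3$ is bounded,
\[
b_1=(1-\omega^2)^{-3/2}\big(1+O(|t|^{-8/7})\big),\qquad b_2=(1+\omega)^{-1}+o(1).
\]
We regard (\ref{imag}) as a linear equation with given coefficients. Its solution is proportional to $\lambda$, so we may take $\lambda=1$.

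In the variable $\tau=P\omega/h$, the solution converges locally uniformly, with its derivative, to
\[
\frac1P\int_0^\tau\sinh(\tau-\tau')\im\phi_+(-i\tau')\,d\tau' .
\]
Rotating the contour gives
\[
\int_0^\infty e^{-\tau}\im\phi_+(-i\tau)\,d\tau=\int_0^\infty\phi(s)\cos s\,ds>0 .
\]
So the limit behaves like a positive multiple of $e^\tau$.

Choose $C_1$ so that $j\ge C_1(1+\int_0^\omega|j|)$ makes the right side of (\ref{imag}) at least $j/8$. At a large fixed $\tau$ this inequality holds strictly, and $q=\sigma b_1j'/(P^2j)$ exceeds $h/(2P)$. While the inequality persists,
\[
q'\ge\frac18-\frac{2P^2}\sigma q^2 ,
\]
so $q\ge h/(5P)$. This gives $j'/j\ge d^{3/2}/(Ch)\ge h^{-1/7}/C>C_1$, and the inequality does persist. Hence $j'(\omega_R)>0$.
\prfe

Define
\[
\ell=\Big(\frac{\sqrt2\,\sigma}{P^2}\Big)^{2/7},\qquad a(\sigma,\alpha)=\frac{2\alpha}{\ell^2}.
\]
For $c=2\sigma$ this is the parameter in (\ref{inner}).

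\begin{prop}\label{match}
Take a sequence of solutions of (\ref{ie}) satisfying (\ref{hyp}) with a fixed $K$. Suppose that $\sigma\to0$ and $a(\sigma,\alpha)\to a\notin{\cal Z}$. Then eventually $\sgn\lambda=\Sigma(a)$.
\end{prop}
\prf
Fix a large $R$. On the level line $\re t=R$ set
\[
\omega=1-\ell\xi,\qquad p=1-\ell F^{-2}.
\]
For bounded $\xi$ we have $t\to\frac{4\sqrt2}7\xi^{7/4}$. By Lemma~\ref{continue}, $F=\xi^{-1/2}(1+O(|t|^{-2}))$ and $dF/d\xi$ is locally bounded. Moreover $\eta'=\ell(\xi-F^{-2})$ and $\Rem=O(\ell^2)$, while
\[
\frac d{dF}\Big(\sqrt{2\ell}\;U(1-\ell F^{-2})\Big)\to1-aF^4 .
\]
So by (\ref{de}), every subsequence has a further subsequence along which $F$ converges to a solution of (\ref{inner}). The limit is slow on the half-line $t=R-is$, $s\ge0$. By Lemma~\ref{ode}(b) it is $F_a$. At the real end point,
\[
\ell^{-1}\im\eta'(\omega_R)\to-\im F_a^{-2},
\]
and this number has the sign $\Sigma(a)$. Lemma~\ref{sign} finishes the proof.
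\prfe

\section{Velocity selection}\label{s:main}
{\em Proof of Theorem~\ref{modified}.}
Let $m=15/2$. The map $\K$ is smooth from a ball of $\Y^{m+2}$ to $\X^m$, and $\K(0)$ lies in every $\X^j$. Up to terms bounded from $\Y^{m+1}$ to $\X^m$, we have $\K'(0)n=-(1-\alpha\cos4\theta_0)n''$. Since $\im Z=y_0(1+P^{-1}n\cos\theta_0)$, the map $n\mapsto\phi(\im Z/h)$ from a ball of $\Y^m$ to $\X^m$ has Lipschitz constant $O(h^{-m})$.

We look for $n=n_0+n_1$, where $n_0=-h^2B\K(0)$ and $(n_1,\lambda)$ is given by Lemma~\ref{resolvent} applied to some $g\in\X^m$. Equation (\ref{ie}) becomes
\[
g=-N(n)-h^2\big(\K(n)-\K(0)+n_1''\big)+\lambda\big(\phi(\im Z/h)-\phi_h\big).
\]
At $g=0$ the right side is $O(h^4)$ in $\X^m$. On a ball $\|g\|_{\X^m}\le C_2h^4$ we have, for small $h$,
\[
\|n\|_{\Y^{m+1}}\le Ch^2,\qquad\|n\|_{\Y^{m+2}}\le Ch^{3/2},\qquad|\lambda|\le Ch^{m+7/2}.
\]
By Lemmas~\ref{expand}(a) and~\ref{resolvent}, the three terms on the right have Lipschitz constants at most
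\[
Ch^2h^{-3/2},\qquad Ch^2\big(h^{-3/2}+(\alpha+h^{3/2})h^{-5/2}\big),\qquad Ch^{-1/2}h^2 .
\]
Since $\alpha\le h$, each is $O(h^{1/2})$. The contraction principle gives a solution which depends continuously on $(\sigma,\alpha)$ and satisfies the stated bounds.
\prfe

\noindent{\em Proof of Theorem~\ref{main}.}
By Proposition~\ref{stokes}, ${\cal Z}$ is discrete and $\Sigma$ is locally constant off ${\cal Z}$. For every large integer $j$, $\Sigma$ changes sign at a point with $Ja^{7/8}\in(j\pi+\vartheta,(j+1)\pi+\vartheta)$. We choose one such point for each $j$ and number them $a_1<a_2<\dots$. Neither ${\cal Z}$ nor the $a_j$ depend on $S$.

{\bf Existence.} Take $a_-<a_j<a_+$ so close that $a_j$ is the only point of ${\cal Z}$ in $[a_-,a_+]$. For small $\alpha>0$ consider the interval of those $\sigma$ for which $a(\sigma,\alpha)\in[a_-,a_+]$. On it $\alpha\approx\sigma^{4/7}$. So Theorem~\ref{modified} applies, and its solutions satisfy (\ref{hyp}) with $K$ independent of $\alpha$. By Proposition~\ref{match}, $\lambda$ has opposite signs at the two ends of the interval when $\alpha$ is small. Being continuous, it vanishes in between. This gives a needle crystal with speed $c=2\sigma$, with real analytic interface and $\|n\|_{\Y^8}\le C\sigma$. Since $a_\pm$ may be taken arbitrarily close to $a_j$, we can arrange that $a(\sigma,\alpha)\to a_j$ as $\alpha\to0$. This is (a).

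{\bf Selection.} A needle crystal satisfying (\ref{near}) solves (\ref{ie}) with $\lambda=0$. By Lemma~\ref{zst}, $n=-B(N(n)+\sigma\K(n))$. Lemma~\ref{expand}(a) and interpolation give
\[
\|n\|_{\Y^{11/2}}\le C\|n\|_{\Y^{13/2}}^2+C\sigma\le C\delta_*\|n\|_{\Y^{11/2}}+C\sigma .
\]
If $\delta_*$ is small, the sequence in (b) therefore satisfies (\ref{hyp}). A limit point $a\notin{\cal Z}$ would give $\lambda\ne0$ by Proposition~\ref{match}. This proves (b). Part (c) follows because $0\notin{\cal Z}$.
\prfe

\begin{thebibliography}{99}
\bibitem{Lu} Luckhaus, S.: Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting temperature. {\em Europ. J. Appl. Math.} {\bf 1}, 101--111 (1990)
\end{thebibliography}

\end{document}
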